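\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\ii}{\mathrm i}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[First integrals of Yang-Mills fields]{Classification of analytic
first integrals, local or nonlocal, of the Yang-Mills fields on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

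\begin{abstract}
All gauge invariant real analytic conserved quantities of the
Yang-Mills equations on $\R\times T^d$, $d\geq2$, with a compact
semi-simple structure group are determined. No locality is assumed.
It is shown that every such quantity is a function of the energies and
momenta of the components of the field in the simple ideals of the Lie
algebra. For a simple group only energy and momentum remain. Thus the
full Yang-Mills field equations are non-integrable in the sense of
Poincar\'e. For smooth conserved quantities the same conclusion holds to
infinite order at the regular flat connections.
\end{abstract}

\maketitle

\section{Introduction}

A first integral of an evolution equation is a function of the Cauchy
data that is constant along solutions. The most accessible first
integrals are the local ones, obtained by integrating a density that
depends on finitely many derivatives of the field. For variational
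equations Noether's theorem ties these to generalized symmetries, and both
can be classified by computations on jet spaces \cite{Olver}. Much of the
structure of an integrable equation, however, is carried by nonlocal
integrals, such as the trace of a monodromy matrix or the charges of the
two-dimensional sigma model \cite{LP}. To decide whether a field theory
has hidden conservation laws one must therefore admit arbitrary functions
on its phase space.

In this paper we settle this question, in the real analytic category, for
the Yang-Mills equations with periodic boundary conditions. Periodicity is
the natural setting for the problem. For fields decaying at infinity, wave
operators, wherever they exist, carry all the integrals of the free
equation over to the nonlinear one, whether it is integrable or not.

The local side of the problem, raised by Tsujishita \cite{Tsujishita}, has
received much attention. Torre \cite{Torre} classified the natural
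symmetries of the Yang-Mills equations. Pohjanpelto \cite{Pohjanpelto},
whose paper is our starting point, classified all generalized symmetries
on Minkowski space. For a compact semi-simple group they reduce to gauge
symmetries and to conformal symmetries of the simple components. For the
passage from symmetries to local conservation laws, see \cite{Anco},
\cite{BBH}. In contrast, Maxwell's equations have local conservation laws
of arbitrarily high order \cite{AP}.

On the nonlocal side there is evidence in both directions. Polyakov
\cite{Polyakov} proposed that Yang-Mills fields, regarded as chiral fields
on loop space, should carry hidden conserved quantities. Ferreira and
Malavazzi \cite{FM} have recently described an infinite family of
commuting nonlocal charges on Minkowski space, which can be expressed as
ordered integrals over the sphere at infinity. On the other hand, the
spatially homogeneous reductions of the equations are chaotic
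\cite{BMM}, and Ziglin \cite{Ziglin} proved that a reduction with two
degrees of freedom is non-integrable. Such results do not restrict the
number of integrals of the field equations, because an integral may vanish
identically on the reduced system, as the momentum does. The
Coleman-Mandula theorem \cite{CM} and the theory of Zakharov and Schulman
\cite{ZS} do concern fields, but they are formulated in terms of
scattering and deal with charges whose principal part is quadratic. For
some wave and Schr\"odinger type equations on tori, non-integrability has
been proved for finite dimensional subsystems of a truncated normal form
\cite{GGMP}. We know of no earlier result that limits the nonlocal
integrals of the full Yang-Mills equations.

Our proof follows the scheme of Poincar\'e \cite{Poincare}, \cite{Kozlov},
which also underlies \cite{ZS}: the leading term of an integral has to
commute with the resonant part of the perturbation. We expand about the
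constant abelian connections, whose role as slow variables is familiar
from the quantum theory on a torus \cite{Luscher}. The frequencies of the
charged Fourier modes depend on the connection, and two features of this
dependence are decisive. First, the frequencies have conical
singularities. These force the leading term of an integral to depend on
the slow variables only through the energies. Second, by moving the
connection any three interacting modes can be made collinear, and hence
resonant. The cubic interaction vanishes at such a resonance, but only to
first order, while the frequency mismatch vanishes to second order. This
is the collinear singularity known from gluon splitting \cite{AlP}. It
yields enough conditions to determine leading terms of every degree from
the cubic interaction alone.

Let $M$ be a flat torus of dimension $d\geq2$, and let $\fg$ be a compact
semi-simple Lie algebra with simple ideals $\fg_1,\dots,\fg_n$. Cauchy
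data are pairs $(A,E)\in H^s\times H^{s-1}$ of $\fg$-valued one-forms on
$M$, where $s>d/2+1$ is an integer. Let $\cC$ be the set of data
satisfying the Gauss constraint. Write $\cH_c\in\R$ and $\cP_c\in\R^d$ for
the energy and the momentum of the $\fg_c$-component of the field; they
satisfy $\cH_c\geq|\cP_c|$. By a first integral we mean a function whose
restriction to $\cC$ is gauge invariant and conserved. Precise definitions
are given in Section \ref{S:prelim}. We will prove the following Theorem.

\begin{theorem}\label{T:main}
Let $I$ be a real analytic first integral of the Yang-Mills equations on
$\R\times M$, defined on a neighborhood of $\cC$. Then
\[
I=\Phi(\cH_1,\cP_1,\dots,\cH_n,\cP_n)\qquad\text{on }\cC
\]
for some function $\Phi$, which is real analytic near the origin and on
the product of the open cones $\cH_c>|\cP_c|$. In particular, if $\fg$ is
simple, then $I$ is a function of the energy and the momentum.
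\end{theorem}

The main step is a statement about small fields that requires no
analyticity. Fix a maximal abelian subalgebra $\ft\subset\fg$. Call a
constant $\ft$-valued potential $a$ \emph{regular} if the only covariantly
constant $\fg$-valued functions on $M$ are the elements of $\ft$.

\begin{theorem}\label{T:smooth}
Let $I$ be a smooth first integral whose domain contains $(a,0)$ for every
regular $a$; for example, the domain may be the set of data of energy less
than some positive number. Then there is a formal power series $\Phi$ in
$n(d+1)$ variables such that, for every regular $a$ and every $m$,
\[
I(u)=\Phi_m(\cH(u),\cP(u))+O\bigl(\|u-(a,0)\|^{2m+2}\bigr),\qquad u\in\cC,
\]
where $\Phi_m$ is the sum of the terms of $\Phi$ of degree at most $m$. If
$I$ is real analytic, then $\Phi$ converges, and $I=\Phi(\cH,\cP)$ on
$\cC$ near each of these points $(a,0)$.
\end{theorem}

The functions admitted in Theorem \ref{T:main} include integrals of
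polynomial densities of any differential order, Wilson loops with
insertions of the field, and convergent series of these. By the Theorem, no
Lax representation of the periodic problem, on loop space or otherwise, can
produce a new gauge invariant integral that is analytic in the data. The
Theorem also gives a nonlocal counterpart of \cite{Pohjanpelto}. On a dense
open subset of $\cC$, the Hamiltonian symmetry generated by $I$ is, modulo
gauge, a combination of time and space translations of the simple
components, with the derivatives of $\Phi$ as coefficients. Polynomial
dependence on time produces nothing more; see Corollary \ref{C:time}.

The assumptions on $\fg$ and $d$ are needed. For abelian $\fg$ the energy
of each Fourier mode is conserved. For $d=1$ every invariant polynomial in
$E$ is conserved. We make no claim about integrals that are singular at
flat connections, or about nonlocal symmetries that are not Hamiltonian.

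Section \ref{S:prelim} introduces coordinates near the regular potentials
and records the equations of motion in these coordinates. The two Theorems
are proved in Section \ref{S:proof}. The proofs of two technical
Propositions from Section \ref{S:prelim} are given in the Appendix.

\section{Preliminaries}\label{S:prelim}

Write $M=\R^d/\Gamma$ and
$\Lambda=\{k\in\R^d:k\cdot\Gamma\subset2\pi\mathbf Z\}$. Integrals over
$M$ are normalized so that $\int1=1$. Repeated spatial indices $\mu,\nu$
are summed. Fix an invariant inner product $\langle\,,\rangle$ on $\fg$. A
dot denotes the inner product on $\R^d$ or on $\R^d\otimes\fg$. All inner
products are extended complex \emph{bilinearly}, and $|z|^2=z\cdot\bar z$.

Given a potential $A$, put $D_\mu=\partial_\mu+[A_\mu,\,\cdot\,]$ and
\begin{gather*}
F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu],\qquad
\cV(A)=\tfrac14\int\langle F_{\mu\nu},F_{\mu\nu}\rangle,\\
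(d_A\chi)_\mu=D_\mu\chi,\qquad \dv_AE=D_\mu E_\mu,\qquad
\Delta_A=\dv_Ad_A .
\end{gather*}
In the temporal gauge the Yang-Mills equations are
\begin{equation}\label{E:YM}
\dot A_\nu=E_\nu,\qquad
\dot E_\nu=D_\mu F_{\mu\nu}=-\delta\cV/\delta A_\nu,
\end{equation}
on the constraint set
$\cC=\{(A,E)\in H^s\times H^{s-1}:\dv_AE=0\}$. A \emph{first integral} is
a smooth real function $I$ on an open subset of $H^s\times H^{s-1}$ with
the following two properties. At each point of $\cC$ in its domain, $dI$
annihilates the gauge vectors $(d_A\chi,[E,\chi])$, $\chi\in H^{s+1}$. At
each such point with $A,E\in C^\infty$, it also annihilates the vector
\eqref{E:YM}. The basic examples are
\[
\cH_c=\tfrac12\int|E_c|^2+\cV(A_c),\qquad
\cP_{c,\mu}=-\int\langle E_{c,\nu},F_{c,\mu\nu}\rangle ,
\]
where the subscript $c$ denotes the component in $\fg_c$. For any unit
vector $\bn\in\R^d$,
\begin{equation}\label{E:dominant}
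\cH_c-\bn\cdot\cP_c=\tfrac12\sum_\nu\int|E_{c,\nu}+\bn_\mu F_{c,\mu\nu}|^2
+\Bigl(\cV(A_c)-\tfrac12\sum_\nu\int|\bn_\mu F_{c,\mu\nu}|^2\Bigr),
\end{equation}
and both terms on the right are non-negative.

The operator $\Delta_A:H^s\to H^{s-2}$ is Fredholm of index zero, with
kernel $\ker d_A$. We call $A$ \emph{irreducible} if this kernel is zero,
or equivalently, if $\dv_A$ is onto. The following fact is proved in the
Appendix. It is needed only for passing from Theorem \ref{T:smooth} to
Theorem \ref{T:main}.

\begin{proposition}\label{P:dense}
The pairs $(A,E)\in\cC$ with $A$ irreducible are dense in $\cC$.
\end{proposition}

Next we introduce the Fourier modes. Write $\ft=\ft_1+\cdots+\ft_n$, and
let $R_c\subset\ft^*$ be the set of roots of $\fg_c$. Choose root vectors
$y_\alpha\in\fg^{\C}$ with
\[
[\tau,y_\alpha]=\ii\alpha(\tau)y_\alpha\quad(\tau\in\ft),\qquad
\bar y_\alpha=y_{-\alpha},\qquad\langle y_\alpha,y_{-\alpha}\rangle=1 .
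\]
Let $\fa=\R^d\otimes\ft$ be the space of constant $\ft$-valued one-forms.
Each root defines a linear surjection $\alpha:\fa\to\R^d$. The set $J$ of
\emph{modes} is the disjoint union of the sets
\[
J_c=\bigl(\Lambda\times(R_c\cup\{0\})\bigr)\setminus\{(0,0)\},
\qquad1\leq c\leq n.
\]
A mode $j=(k_j,\alpha_j)$ is \emph{charged} if $\alpha_j\neq0$ and
\emph{neutral} otherwise. The letter $S$ will always denote a finite set
of modes with $S=-S$. For $a\in\fa$ put
\[
p_j(a)=k_j+\alpha_j(a),\qquad\omega_j(a)=|p_j(a)| .
\]
For charged $j$ the set $\Sigma_j=\{p_j=0\}$ is an affine subspace of
$\fa$ of codimension $d$. These subspaces form a locally finite family,
and $\Sigma_i=\Sigma_j$ only if $i=\pm j$. The complement $U$ of their
union is the set of regular potentials. It is connected because $d\geq2$.
Let $U_S\supset U$ be the complement of the union of the $\Sigma_j$ with
$j\in S$.

Let $p_j^\perp\subset\R^d$ be the hyperplane orthogonal to $p_j(a)$, and
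define complex vector spaces
\[
V_j(a)=p_j^\perp\otimes\C y_{\alpha_j}\quad(j\text{ charged}),\qquad
V_j(a)=p_j^\perp\otimes\ft_c^{\C}\quad(j\in J_c\text{ neutral}).
\]
Put $V_S=\bigoplus_{j\in S}V_j$ and $V=\bigcup_SV_S$. The vector bundle
$V_S$ over $U_S$ has a connection $\nabla$, given by differentiation
followed by orthogonal projection. Its parallel transport acts on each
$V_j$ through a real isometry of the hyperplanes $p_j^\perp$. Along a
straight segment in $U_S$ from $a$ to $a'$ this isometry is
\begin{equation}\label{E:transport}
T_{a'a}u=u-\frac{u\cdot\hat p'}{1+\hat p\cdot\hat p'}(\hat p+\hat p'),
\end{equation}
where $\hat p,\hat p'$ are the unit vectors along $p_j(a),p_j(a')$. In
particular, $T_{a'a}$ is an analytic and algebraic function of $(a,a')$.

Let $\pi$ be the $L^2$-projection of $\fg$-valued functions, or one-forms,
onto the constant $\ft$-valued ones. For $a\in U$ call a one-form $B$
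\emph{transverse} if $\dv_aB=0$ and $\pi B=0$. Equivalently,
\[
B=\sum_{j\in J}B_j\exp(\ii k_j\cdot x),\qquad B_j\in V_j(a),\quad
B_{-j}=\bar B_j .
\]
The projection $\pr_a$ onto the transverse forms is a Fourier multiplier
depending analytically on $a\in U$. Every one-form has an orthogonal
decomposition $E=\pi E+\pr_aE+d_a\phi$ with a unique $\phi\in\ker\pi$. We
describe a pair $B\in H^s$, $\Pi\in H^{s-1}$ of transverse forms by the
independent amplitudes
\[
z_j=\frac{\omega_jB_j+\ii\Pi_j}{\sqrt{2\omega_j}}\in V_j(a),
\qquad\text{so that}\qquad B_j=\frac{z_j+\bar z_{-j}}{\sqrt{2\omega_j}} .
\]
For $e=e_1+\cdots+e_n\in\fa$, $e_c\in\R^d\otimes\ft_c$, define
\[
h_c=\tfrac12|e_c|^2+\sum_{j\in J_c}\omega_j|z_j|^2,\qquad
P_c=\sum_{j\in J_c}k_j|z_j|^2,\qquad
q=\sum_{j\in J}\alpha_j|z_j|^2\in\ft^* .
\]
The part of $\cV(a+B)$ that is cubic in $B$ is
\begin{equation}\label{E:V3}
\cV_3=\int\langle\partial_\mu B_\nu+[a_\mu,B_\nu],[B_\mu,B_\nu]\rangle ,
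\end{equation}
and we regard it as a function of $a$, $z$, $\bar z$. The symbol $O(r)$
stands for terms of order at least $r$ in $(e,z)$. The next Proposition
expresses the equations in a Coulomb gauge centered at the moving point
$a$. Its proof is given in the Appendix.

\begin{proposition}\label{P:slice}
There is a real analytic map
\[
\Theta(a,e,z)=(a+B,\;e+\Pi+d_a\phi),\qquad\phi=O(2),
\]
defined for $a\in U$ and for $(e,B,\Pi)$ small in
$\fa\times H^s\times H^{s-1}$, locally uniformly in $a$, with the following
properties.

{\rm(i)} $\Theta(a,e,z)\in\cC$ if and only if $q(z)=0$. Every $u\in\cC$
near $(a_0,0)$, $a_0\in U$, is carried by a gauge transformation near the
identity to a point $\Theta(a,e,z)$ with $(a-a_0,e,B,\Pi)$ of size
$O(\|u-(a_0,0)\|)$.

{\rm(ii)} If $q(z)=0$, then $\cH_c\circ\Theta=h_c+O(3)$ and
$\cP_c\circ\Theta=P_c$.

{\rm(iii)} If $z\in V(a)$ and $q(z)=0$, then $\Theta(a,e,z)$ is a pair of
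smooth forms. At this pair the vector \eqref{E:YM} differs by a gauge
vector from $d\Theta(X)$, where $Xq=0$ and $X$ has the components
\begin{align*}
\dot a&=e+O(3),\\
\dot e&=-\sum_j\bigl(|z_j|^2+\operatorname{Re}z_j\cdot z_{-j}\bigr)
\operatorname{grad}\omega_j+O(3),\\
\nabla_tz_j&=-\ii\omega_jz_j+\frac{d\omega_j(e)}{2\omega_j}\,\bar z_{-j}
-\ii\frac{\partial\cV_3}{\partial\bar z_j}+O(3).
\end{align*}
\end{proposition}

A \emph{fiber polynomial} of degree $m$ is a function $f(a,e,z)$, where
$a\in U$, $e\in\fa$, $z\in V(a)$, whose restriction to each $V_S$ is a
homogeneous polynomial of degree $m$ in $(e,z,\bar z)$ with coefficients
smooth in $a$. For a function $W$ let $X_W$ be the vector field
\[
\dot z_j=-\ii\,\partial W/\partial\bar z_j,\qquad
\dot{\bar z}_j=\ii\,\partial W/\partial z_j,
\]
with $a$ and $e$ held fixed, and write $\{f,W\}=X_Wf=-X_fW$.

Let $\cN\subset V$ and $\cN_S\subset V_S$ be the cones $q=0$. They are
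preserved by parallel transport. We write $f\approx g$ if $f=g$ whenever
$z\in\cN$. Two elementary facts will be used repeatedly.

First, a small element of $\ft^*$ is a combination of roots with small
non-negative coefficients. Hence a small value of $q$ can be cancelled by
slightly increasing $|z_j|$ in one prescribed mode $(k,\alpha)$ for each
root $\alpha$. We call this \emph{compensating the charge}. It shows, for
example, that $\cN$ is dense in the cone $q=0$ of the Sobolev space.

Second, increasing all $|z_j|^2$, $j\in S$, by the same amount does not
change $q$. Hence the points with all $z_j\neq0$ are dense in $\cN_S$. For
large $S$ the differential $dq$ is onto at these points. Consequently, if
$f\approx0$ and a vector field $Z$ annihilates $q$, then $Zf\approx0$.

The \emph{frequency} of a monomial of degree $m_j$ in $z_j$ and $m_j'$ in
$\bar z_j$, $j\in J$, is the function
$\Omega=\sum_j(m_j-m_j')\omega_j$ on $U$. We write $f_\Omega$ for the sum
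of the terms of $f$ of frequency $\Omega$. Since $\cN$ is invariant under
independent rotations of the phases of the $z_j$, the relation $f\approx0$
implies $f_\Omega\approx0$. For charged $j$ the function $\omega_j$ is
continuous on $\fa$ and fails to be differentiable exactly on $\Sigma_j$.
Therefore
\begin{equation}\label{E:indep}
\text{$1$ and the $\omega_j$, one for each charged pair $\pm j$, are
linearly independent.}
\end{equation}

A \emph{triad} is a triple of modes $j_1,j_2,j_3=j_1+j_2$ in the same
$J_c$, not all neutral. Either all three are charged, and then
$\alpha_{j_1},\alpha_{j_2}$ are linearly independent, or exactly one is
neutral and the roots of the other two belong to a pair $\pm\alpha$. We
abbreviate $\alpha_{j_r},p_{j_r},\omega_{j_r}$ to $\alpha_r,p_r,\omega_r$.
The \emph{polarizations} $u_r\in p_r^\perp\otimes\C$ are defined by
\[
z_{j_r}=u_r\otimes y_{\alpha_r}\quad(j_r\text{ charged}),\qquad
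u_r=\alpha(z_{j_r})\quad(j_r\text{ neutral}),
\]
where $\alpha$ is positive for a fixed ordering of the roots. A
\emph{mirror form} of the triad is any trilinear form in $z_{-j_1}$,
$z_{-j_2}$, $\bar z_{-j_3}$.

\begin{proposition}\label{P:vertex}
No term of $\cV_3$ has frequency zero. For a triad, the function
$\Omega=\omega_1+\omega_2-\omega_3$ differs from $0$ and from all
$\pm2\omega_j$, and
\begin{multline}\label{E:vertex}
\cV_{3,\Omega}=\frac{\gamma}{\sqrt{\omega_1\omega_2\omega_3}}
\bigl((u_1\cdot u_2)(p_2\cdot\bar u_3)-(u_2\cdot\bar u_3)(p_3\cdot u_1)\\
+(u_1\cdot\bar u_3)(p_1\cdot u_2)\bigr)+\cV',
\end{multline}
where $\gamma\neq0$ is a constant and the mirror form $\cV'$ is the
corresponding expression for the triad $-j_1,-j_2,-j_3$.
\end{proposition}

\begin{proof}
A term of \eqref{E:V3} involves $B_{i_1},B_{i_2},B_{i_3}$, where the modes
lie in one $J_c$, have sum zero, and are not all neutral. No two of the
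charged ones are equal or opposite, since $2\alpha$ is not a root and
$(0,0)$ is not a mode. By \eqref{E:indep}, the frequency of any resulting
monomial differs from $0$ and $\pm2\omega_j$. Moreover, the frequency
determines the charged modes of the monomial up to sign, and it determines
which of them enter through $z$ and which through $\bar z$. The total root
must vanish, so these signs can only be reversed simultaneously. The
neutral mode, if there is one, is then determined as well. Thus only the
two groups of terms in \eqref{E:vertex} have frequency $\Omega$.

If $B_{i_r}=\epsilon_r\otimes y_r$ and $\xi_r=p_{i_r}$, the trilinear part
of \eqref{E:V3} is
\[
\ii\langle y_1,[y_2,y_3]\rangle\sum_{\text{cyclic}}
(\epsilon_1\cdot\epsilon_2)\,(\xi_2-\xi_1)\cdot\epsilon_3
=2\ii\langle y_1,[y_2,y_3]\rangle\sum_{\text{cyclic}}
(\epsilon_1\cdot\epsilon_2)(\xi_2\cdot\epsilon_3),
\]
because $\xi_1+\xi_2+\xi_3=0$ and $\xi_r\cdot\epsilon_r=0$. Now take
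$(i_1,i_2,i_3)=(j_1,j_2,-j_3)$, and use
$\langle\tau,[y_\alpha,y_{-\alpha}]\rangle=\ii\alpha(\tau)$ and
$\langle y_\alpha,[y_\beta,y_{-\alpha-\beta}]\rangle\neq0$.
\end{proof}

\section{First integrals of the Yang-Mills equations}\label{S:proof}

Let $I$ be a smooth first integral as in Theorem \ref{T:smooth}, and let
$f_m$ be the term of degree $m$ in the Taylor expansion of $I\circ\Theta$
with respect to $(e,z)$. Each $f_m$ restricts to a real fiber polynomial.
We will show that the first $f_m$ that does not vanish on $\cN$ agrees
there with a polynomial in $h=(h_1,\dots,h_n)$ and $P=(P_1,\dots,P_n)$.

Write $\partial_ef\in\fa$ for the gradient of $f$ in $e$. Write
$\nabla_\xi f$ for the derivative of $f$ as $a$ moves in the direction
$\xi\in\fa$, with $e$ fixed and $z$ parallel. Define
\[
Yf=\nabla_ef-\sum_j|z_j|^2\,d\omega_j(\partial_ef).
\]
The vector field $Y$ describes a particle moving in $U$ in the potential
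$\sum|z_j|^2\omega_j$. It annihilates every $|z_j|^2$ and every $h_c$.

\begin{lemma}\label{L:leading}
Suppose that $f_r\approx0$ for $r<m$, and put $f=f_m$. Then
\begin{equation}\label{E:leading}
f_\Omega\approx0\quad\text{for }\Omega\neq0,\qquad Yf\approx0,
\end{equation}
and for the frequency $\Omega$ of every triad,
\begin{equation}\label{E:divisible}
\{f,\cV_{3,\Omega}\}\approx\ii\,\Omega\,(f_{m+1})_\Omega .
\end{equation}
\end{lemma}

\begin{proof}
By density, the $f_r$ with $r<m$ vanish on the whole cone $q=0$ of the
Sobolev space. Let $z\in\cN$ be a point at which $dq$ is onto. For small
$\varepsilon\neq0$ the cone is a submanifold near
$(a,\varepsilon e,\varepsilon z)$, and the vector $X$ of Proposition
\ref{P:slice} is tangent to it. Hence $X$ annihilates
$I\circ\Theta-\sum_{r<m}f_r$ at this point. The coefficients of
$\varepsilon^m$ and $\varepsilon^{m+1}$ in this identity give, at $z$ and
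then by continuity on all of $\cN$,
\begin{equation}\label{E:homological}
X_0f\approx0,\qquad X_0f_{m+1}+Yf+Y'f+\{f,\cV_3\}\approx0 .
\end{equation}
Here $X_0$ is the field $\dot z_j=-\ii\omega_jz_j$, and $Y'$ consists of
the terms of $X$ displayed with $z_j\cdot z_{-j}$ and $\bar z_{-j}$. The
fields $X_0$, $Y$, $Y'$ and the Hamiltonian fields of the
$\cV_{3,\Omega}$ all annihilate $q$.

The field $X_0$ multiplies a term of frequency $\Omega$ by $-\ii\Omega$. A
non-zero frequency is an analytic function on the connected set $U$, so it
is non-zero on a dense subset. This proves the first relation in
\eqref{E:leading}. Next, $Y$ preserves frequencies, while each term of $Y'$
shifts them by some $\pm2\omega_j$. By Proposition \ref{P:vertex}, the parts
of frequency $0$ and $\Omega$ of the second equation in
\eqref{E:homological} are the two remaining assertions.
\end{proof}

Call a fiber polynomial $G$ \emph{parallel} if it does not depend on $e$
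and $\nabla_\xi G\approx0$ for all $\xi$. Its restriction to $\cN$ is then
invariant under transport along any path in $U$. In the next Lemma we solve
the equation $Yf\approx0$.

\begin{lemma}\label{L:slow}
Let $f$ be a real fiber polynomial with $Yf\approx0$. Then
\begin{equation}\label{E:hG}
f\approx\sum_{\mathbf r}h^{\mathbf r}G_{\mathbf r},\qquad
h^{\mathbf r}=h_1^{r_1}\cdots h_n^{r_n},
\end{equation}
where the sum is finite and the $G_{\mathbf r}$ are real and parallel.
\end{lemma}

\begin{proof}
We use induction on the degree $\ell$ in $e$ of the restriction of $f$ to
$\cN$. Let $K$ and $g$ be the parts of $f$ of degrees $\ell$ and $\ell-2$
in $e$, with $g=0$ if $\ell<2$. The parts of $Yf$ of degrees $\ell+1$ and
$\ell-1$ give
\begin{equation}\label{E:Killing}
\nabla_eK\approx0,\qquad
\nabla_eg\approx\sum_j|z_j|^2d\omega_j(\partial_eK).
\end{equation}
If $\ell=0$, the first equation is the assertion. Let $\ell\geq1$. Our goal
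is the identity
\begin{equation}\label{E:wedge}
\alpha(\partial_eK)\wedge\alpha(e)=0\qquad\text{for }z\in\cN
\text{ and every root }\alpha .
\end{equation}
Fix $S$ and let $z\in\cN_S$.

\emph{Step 1. Extension of $K$ to $U_S$.} By the first equation in
\eqref{E:Killing},
\[
K(a,a'-a,z)=K(a',a'-a,T_{a'a}z)
\]
whenever the segment $[a,a']$ lies in $U$. Given $a_*\in U_S$, choose
points $a_1,\dots,a_N\in U$ with $[a_*,a_r]\subset U_S$, such that
evaluation at the vectors $a_r-a_*$ is an isomorphism from the homogeneous
polynomials of degree $\ell$ on $\fa$ onto $\R^N$. This is possible since
the admissible points form a non-empty open set. Interpolation in $e$ gives
\begin{equation}\label{E:interp}
K(a,e,z)=\sum_{r=1}^N\lambda_r(a,e)\,K(a_r,a_r-a,T_{a_ra}z),
\end{equation}
where the $\lambda_r$ are polynomial in $e$, rational in $a$, and regular
at $a_*$. This holds for those $a$ near $a_*$ for which all $[a,a_r]$ lie
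in $U$. Such $a$ are dense because $d\geq2$, so \eqref{E:interp} holds for
all $a\in U$ near $a_*$.

The right-hand side of \eqref{E:interp} is defined for all $a$ near $a_*$.
Thus the restriction of $K$ to $\cN_S$ has a unique continuous extension
over $U_S$, and by \eqref{E:transport} the extension is locally given by
analytic, algebraic expressions. We have used only that $\nabla_eK=0$ on
$\cN_S$, and that $K$ is smooth in $a\in U$, polynomial in $z,\bar z$, and
a homogeneous polynomial in $e$.

\emph{Step 2. If $i=(k,\alpha)\notin S$, then \eqref{E:wedge} holds over
$\Sigma_i\cap U_S$.} Fix $\rho>0$. Adjoin to $z$ components $z_i,z_{-i}$
with $|z_i|^2=|z_{-i}|^2=\rho$, which does not change $q$. Let
$K^\rho(a,e,z)$ and $g^\rho(a,e,z)$, $a\in U$, be the averages of $K$ and
$g$ over these two spheres. Transport is isometric, so averaging commutes
with $\nabla$. Hence on $\cN_S$,
\begin{equation}\label{E:averaged}
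\nabla_eK^\rho=0,\qquad
\nabla_eg^\rho=2\rho\,\frac{p_i}{|p_i|}\cdot\alpha(\partial_eK^\rho)
+\sum_{j\in S}|z_j|^2d\omega_j(\partial_eK^\rho).
\end{equation}
By Step 1, $K^\rho$ extends smoothly over $U_S$.

Let $a_*\in\Sigma_i$ lie on no $\Sigma_j$ with $j\neq\pm i$; such points
are dense in $\Sigma_i$. Let $z\in\cN_S(a_*)$ and $e,\xi\in\fa$, where
$v=\alpha(e)$ and $b=\alpha(\xi)$ are non-zero and orthogonal. Consider the
points
\[
a(\sigma,t)=a_*+\sigma\xi+te,\qquad|\sigma|,|t|\leq t_0,
\]
at which $p_i$ equals $p=\sigma b+tv$. For small $t_0$ all of them except
$a_*$ lie in $U$. Transport $z$ first in $\sigma$ and then in $t$, and let
$w(\sigma,t)\in\R^d$ be the resulting value of $\alpha(\partial_eK^\rho)$.
The function $w$ is smooth on the whole square.

For $\sigma>0$ integrate the second equation in \eqref{E:averaged} over
$|t|\leq t_0$. The left-hand side gives the difference of the values of
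$g^\rho$ over $a(\sigma,\pm t_0)$. This difference is smooth through
$\sigma=0$, and so is the integral of the sum over $S$. Therefore
\[
\mathcal J(\sigma)=\int_{-t_0}^{t_0}\frac{p}{|p|}\cdot w(\sigma,t)\,dt
\]
has a bounded derivative as $\sigma\downarrow0$. On the other hand,
\[
\partial_\sigma\frac p{|p|}=\frac b{|p|}-\frac{\sigma|b|^2p}{|p|^3},\qquad
w=w(0,0)+O(|p|),\qquad\int_{-t_0}^{t_0}\frac{\sigma\,dt}{|p|^2}=O(1),
\]
and consequently
\[
\mathcal J'(\sigma)=b\cdot w(0,0)\int_{-t_0}^{t_0}\frac{dt}{|p|}+O(1)
=\frac{2\,b\cdot w(0,0)}{|v|}\log\frac1\sigma+O(1),
\]
where $O(1)$ here means bounded as $\sigma\downarrow0$. It follows that
$b\cdot w(0,0)=0$ for every $b\perp v$. This is \eqref{E:wedge} for
$K^\rho$ at $a_*$. Now let $\rho\to0$. By \eqref{E:interp}, the extension
of $K^\rho$ tends to that of $K$ as a polynomial in $e$. Step 2 follows by
continuity in $a_*$.

\emph{Step 3. Proof of \eqref{E:wedge}.} Fix $a_0\in U$,
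$z\in\cN_S(a_0)$ and $e$. Let $U'$ be the set of all $a$ with
$[a_0,a]\subset U_S$. It is open and connected, and its complement lies in
finitely many proper affine subspaces. Let $\psi(a)$ be a component of the
left-hand side of \eqref{E:wedge} at $(a,e,T_{aa_0}z)$. By Step 1, $\psi$
is analytic and algebraic on $U'$.

If $\psi\neq0$, then it satisfies an equation
$Q_0+Q_1\psi+\cdots+Q_r\psi^r=0$ with polynomial coefficients and
$Q_0\neq0$, so its zeros are zeros of $Q_0$. By Step 2, some non-zero
polynomial on $\fa$ then vanishes on $\{\alpha(a)=-k\}$ for all but
finitely many $k\in\Lambda$. This is impossible, as $\Lambda$ is a lattice
of full rank. Hence $\psi(a_0)=0$, and \eqref{E:wedge} holds.

\emph{Step 4. The form of $K$.} For generic $e$ the vectors $\alpha(e)$
are non-zero, and $\alpha(e),\beta(e)$ are linearly independent whenever
$\beta\neq\pm\alpha$. By \eqref{E:wedge},
$\alpha(\partial_eK)=\kappa_\alpha\alpha(e)$ for some scalars
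$\kappa_\alpha$. If $\alpha+\beta$ is a root, linearity gives
$\kappa_\alpha=\kappa_\beta=\kappa_{\alpha+\beta}$. Since the Dynkin
diagram of $\fg_c$ is connected, $\kappa_\alpha$ is the same for all its
simple roots. Thus $\partial_{e_c}K$ is proportional to $e_c$. As
$\dim(\R^d\otimes\ft_c)\geq2$, it follows that
\[
K\approx\sum_{2|\mathbf r|=\ell}G_{\mathbf r}(a,z)
\prod_c\bigl(\tfrac12|e_c|^2\bigr)^{r_c}
\]
for some fiber polynomials $G_{\mathbf r}$. In the equation
$\sum_c\nabla_{e_c}K\approx0$, the $c$th term is odd in $e_c$ and even in
the other components of $e$. Hence each term vanishes. The direction of
$e_c$ is arbitrary, so all $G_{\mathbf r}$ are parallel. Then
$f-\sum h^{\mathbf r}G_{\mathbf r}$ satisfies the hypothesis of the Lemma,
and on $\cN$ it is zero or has lower degree in $e$. This completes the
induction.
\end{proof}

For fixed $a$ and $z$, the $h_c$ are algebraically independent polynomials
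in $e$. Hence the $G_{\mathbf r}$ in \eqref{E:hG} are unique on $\cN$. In
particular, if $f$ satisfies \eqref{E:leading}, each $G_{\mathbf r}$ has
frequency zero on $\cN$. By \eqref{E:indep} this implies that
\begin{equation}\label{E:actions}
\{G_{\mathbf r},|z_j|^2+|z_{-j}|^2\}\approx0\qquad
\text{for every charged }j .
\end{equation}
We next extract the information contained in \eqref{E:divisible}.

\begin{lemma}\label{L:collinear}
Let $f$ be as in Lemma \ref{L:leading}, written in the form \eqref{E:hG}.
For every triad there are $a\in U$ and a unit vector $\bn$ with the
following properties. The vectors $p_1(a),p_2(a),p_3(a)$ are positive
multiples of $\bn$. For each $\delta\in\bn^\perp$ there are mirror forms
$W_1',W_2',W_3'$ such that the polynomials
\begin{equation}\label{E:W}
\begin{aligned}
W_1&=(u_2\cdot\bar u_3)(\delta\cdot u_1)+W_1',\\
W_2&=(u_1\cdot\bar u_3)(\delta\cdot u_2)+W_2',\\
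W_3&=(u_1\cdot u_2)(\delta\cdot\bar u_3)+W_3'
\end{aligned}
\end{equation}
have vanishing bracket on $\cN(a)$ with every $G_{\mathbf r}$.
\end{lemma}

\begin{proof}
If all three modes are charged, $p_1(a)$ and $p_2(a)$ can be prescribed at
will. If one of them is the neutral mode $(l,0)$, prescribe $p_r(a)=l/2$
for one charged $j_r$ with $r\leq2$. In either case we can arrange that
\[
p_r(a)=\beta_r\bn,\qquad\beta_1,\beta_2>0,\quad\beta_3=\beta_1+\beta_2 .
\]
Adding a small generic element of $\bn\otimes\ft$ to $a$ preserves this
form and brings $a$ into $U$. The linear form
$\beta_2\alpha_1-\beta_1\alpha_2$ is non-zero for each type of triad.
Choose $\tau\in\ft$ at which it equals $1$.

Move $a$ along the line $a+\sigma\delta\otimes\tau$, transporting $z$. By
\eqref{E:transport},
\[
p_r(\sigma)=\beta_r\bn+\sigma\alpha_r(\tau)\delta,\qquad
u_r(\sigma)=u_r-\sigma\frac{\alpha_r(\tau)}{\beta_r}(\delta\cdot u_r)\bn
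+O(\sigma^2),
\]
so that
\[
p_{r'}(\sigma)\cdot u_r(\sigma)=\sigma\,
(\beta_r\alpha_{r'}-\beta_{r'}\alpha_r)(\tau)\,
\frac{\delta\cdot u_r}{\beta_r}+O(\sigma^2).
\]
Substitution in \eqref{E:vertex} shows that
$\cV_{3,\Omega}=\sigma\gamma(\beta_1\beta_2\beta_3)^{-1/2}W+O(\sigma^2)$,
where
\begin{equation}\label{E:split}
W=\frac{(u_2\cdot\bar u_3)(\delta\cdot u_1)}{\beta_1}
+\frac{(u_1\cdot\bar u_3)(\delta\cdot u_2)}{\beta_2}
-\frac{(u_1\cdot u_2)(\delta\cdot\bar u_3)}{\beta_3}+W'
\end{equation}
and $W'$ is a mirror form.

The function $\Omega=|p_1|+|p_2|-|p_1+p_2|$ is smooth on $U$,
non-negative, and zero at $a$. Hence it is $O(\sigma^2)$. Transport
preserves $\cN$ and the bracket, and $(f_{m+1})_\Omega$ is smooth.
Dividing \eqref{E:divisible} by $\sigma$ and letting $\sigma\to0$, we find
that $\{f,W\}=0$ on $\cN(a)$ for all $e$. Moreover, $\{h_c,W\}=0$ at $a$,
because $\Omega(a)=0$. Thus
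$\sum h^{\mathbf r}\{G_{\mathbf r},W\}=0$ for all $e$, and so
$\{G_{\mathbf r},W\}=0$ on $\cN(a)$.

The same argument applies at $a+t\bn\otimes\tau$ for small $t$. Along this
line the directions of the $p_r$ are constant, so transport is the identity
on the six spaces $V_{\pm j_r}$. Since $G_{\mathbf r}$ is parallel, we can
carry all the resulting relations back to $a$. The ratio
$x=\beta_1/\beta_2$ varies along the line, and the functions $1/x$, $1$,
$1/(1+x)$ are linearly independent on any interval. Hence suitable linear
combinations of the polynomials \eqref{E:split} have the form \eqref{E:W}.
\end{proof}

Fix a base point $a_0\in U$. For each triad, transport the polynomials
\eqref{E:W} to $V(a_0)$ along some path in $U$. They keep the form
\eqref{E:W}, except that the polarization of each charged mode is now
composed with a real isometry $p_r(a_0)^\perp\to\bn^\perp$. These
isometries will be irrelevant. Let $\mathcal W$ be the set consisting of
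all these polynomials and of the functions $|z_j|^2+|z_{-j}|^2$, $j$
charged. By \eqref{E:actions} and Lemma \ref{L:collinear}, each
$G_{\mathbf r}$ satisfies the hypothesis of the following Lemma.

\begin{lemma}\label{L:rigid}
Let $G$ be a real parallel fiber polynomial with $\{G,W\}=0$ on $\cN(a_0)$
for all $W\in\mathcal W$. Then $G\approx\Psi(P)$ for a polynomial $\Psi$
with constant coefficients.
\end{lemma}

\begin{proof}
Since $G$ and $P$ are parallel, it suffices to work over $a_0$. Let
$b_1,\dots,b_d$ be a basis of $\Lambda$. For $N\geq2$ let $\Lambda_N$ be
the box of lattice points with coordinates between $-N$ and $N$, and let
$S=\{j:k_j\in\Lambda_N\}$. For $z\in V_S$ consider the real linear system
\begin{equation}\label{E:system}
dW_z(v)=0\qquad\text{for all $W\in\mathcal W$ involving only modes in $S$}
\end{equation}
in the unknown $v\in V_S$. Each $W$ has vanishing bracket with $P$ and $q$.
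Hence the system always has the solutions
\begin{equation}\label{E:trivial}
v_j=\ii\bigl(\lambda_c\cdot k_j+\alpha_j(\tau)\bigr)z_j,\quad j\in J_c,
\qquad\text{where }\lambda_c\in\R^d,\ \tau\in\ft ,
\end{equation}
which make up the span of the Hamiltonian fields of the components of $P$
and $q$. We first show that for generic $z$ there are no others. By the
semicontinuity of rank, it is enough to find one point $z\in V_S$, not
necessarily in $\cN_S$, at which every solution has the form
\eqref{E:trivial} with unique $\lambda_c,\tau$. The system splits according
to the simple ideals, so for this purpose we may suppose that $\fg$ is
simple.

Put $L=\{b_1,\dots,b_d,-2b_1\}$. Then $L\cap(-L)=\emptyset$, and for each
$k\in\Lambda_N$ there is $l\in L$ with $k+l\in\Lambda_N$. Let $z_j$ be
non-zero exactly for the modes $(k,\alpha)\in S$ with $\alpha>0$ and the
modes $(l,0)$ with $l\in L$. Choose these components generically. Then we
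may assume the following. Each of the products $u_1\cdot u_2$,
$u_1\cdot\bar u_3$, $u_2\cdot\bar u_3$ of a triad in $S$ is non-zero if the
two components of $z$ involved are non-zero. For $l\in L$ and distinct
positive roots $\alpha,\beta$, the vectors $\alpha(z_{l,0})$,
$\beta(z_{l,0})$ are linearly independent over $\R$. The latter is possible
even for $d=2$, since these vectors are complex.

Let $v$ solve \eqref{E:system}. In each triad used below, at least two of
the three arguments of the mirror forms vanish at $z$. Hence the mirror
forms do not contribute to \eqref{E:system}, and $v$ annihilates the
differentials of the vector-valued functions
\begin{equation}\label{E:three}
(u_2\cdot\bar u_3)u_1,\qquad(u_1\cdot\bar u_3)u_2,\qquad
(u_1\cdot u_2)\bar u_3 .
\end{equation}
Throughout, $\alpha$ and $\beta$ denote positive roots.

Given $k\in\Lambda_N$, choose $l\in L$ with $l-k\in\Lambda_N$. In the triad
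$(l-k,\alpha)$, $(k,-\alpha)$, $(l,0)$ we have $u_2=0$ and
$u_1\cdot\bar u_3\neq0$. The second function in \eqref{E:three} gives
$v_{k,-\alpha}=0$. Similarly, for non-zero $l\in\Lambda_N\setminus L$ the
triads $(0,\alpha)$, $(l,0)$, $(l,\alpha)$ give $\alpha(v_{l,0})=0$ for all
$\alpha$. Thus $v_j=0$ whenever $z_j=0$.

Next consider the triads in $S$ of the forms
\[
(k,\alpha),\ (l,0),\ (k+l,\alpha)\quad(l\in L),\qquad\qquad
(0,\alpha),\ (0,\beta),\ (0,\alpha+\beta).
\]
Here all three scalar products are non-zero. By \eqref{E:three},
$du_r(v)=\kappa_ru_r$ for complex numbers $\kappa_r$ with
$\kappa_1+\kappa_2+\bar\kappa_3=0$. Every mode $(k,\alpha)\in S$ occurs in
such a triad, so $v_{k,\alpha}$ is a multiple of $z_{k,\alpha}$. The
equation \eqref{E:system} for $|z_j|^2+|z_{-j}|^2$ then shows that
$v_{k,\alpha}=\ii\theta_{k,\alpha}z_{k,\alpha}$ with $\theta_{k,\alpha}$
real. The relations among the $\kappa_r$ become
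\begin{equation}\label{E:theta}
\alpha(v_{l,0})=\ii(\theta_{k+l,\alpha}-\theta_{k,\alpha})\,
\alpha(z_{l,0}),\qquad
\theta_{0,\alpha+\beta}=\theta_{0,\alpha}+\theta_{0,\beta}.
\end{equation}
By the first relation, $\theta_{k+l,\alpha}-\theta_{k,\alpha}$ does not
depend on $k$. Since $L$ contains the basis,
$\theta_{k,\alpha}=\lambda_\alpha\cdot k+\theta_{0,\alpha}$ on the box, for
some $\lambda_\alpha\in\R^d$. Thus
$\alpha(v_{l,0})=\ii(\lambda_\alpha\cdot l)\alpha(z_{l,0})$ for $l\in L$.
If $\alpha+\beta$ is a root, the independence of $\alpha(z_{l,0})$ and
$\beta(z_{l,0})$ gives
$\lambda_\alpha=\lambda_\beta=\lambda_{\alpha+\beta}$. The Dynkin diagram
is connected, and every positive root that is not simple is a sum of two
positive roots. Hence all $\lambda_\alpha$ coincide, and by
\eqref{E:theta}, $\theta_{0,\alpha}=\alpha(\tau)$ for some $\tau\in\ft$.
So $v$ has the form \eqref{E:trivial}, and the parameters are clearly
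unique. This proves the claim about generic $z$.

We return to general $\fg$. Let $z\in\cN_S$ have all its components
non-zero. Then the components of $dP$ and $dq$ are linearly independent at
$z$. Approximate $z$ by generic points $z'\in V_S$. Compensate the charge
of $z'$ in a fixed finite set of modes outside $S$, obtaining points
$z''\in\cN$ that tend to $z$. By hypothesis, the $V_S$-component of
$X_G(z'')$ solves \eqref{E:system} at $z'$, and so it has the form
\eqref{E:trivial}. Passing to the limit, we see that the differential of
$G|_{V_S}$ at $z$ is a linear combination of the components of $dP$ and
$dq$.

In the open set where all $z_j\neq0$, $j\in S$, a level set of $(P,q)$ is a
manifold. It is the product of a convex set in the variables
$\rho_j=|z_j|^2$ with a product of odd-dimensional spheres, so it is
connected. Hence $G$ is constant on each such level set with $q=0$. In
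particular, on $\cN_S$ it agrees with its average over the spheres, which
is a polynomial in the $\rho_j$. On a non-empty open subset of the linear
space $\sum\rho_j\alpha_j=0$, this polynomial is constant along the fibers
of the linear map $P$. Therefore $G=\Psi(P)$ on $\cN_S$ for a polynomial
$\Psi$. Finally, $P$ maps $\cN_S$ onto $\R^{nd}$, so $\Psi$ does not depend
on $N$.
\end{proof}

For the proofs of the Theorems we need one family of explicit data. For
each $c$ choose non-zero $l_{c,0},\dots,l_{c,d}\in\Lambda$ such that the
vectors $(|l_{c,r}|,l_{c,r})$ form a basis of $\R^{1+d}$. Fix $a\in U$. For
$x=(x_{c,r})\in\R^{n(d+1)}$ let $z$ be $x_{c,r}$ times a fixed unit vector
in the neutral mode $(l_{c,r},0)\in J_c$, and zero in all other modes. The
corresponding pair $u(x)=(a+B,\Pi)$ is $\ft$-valued and lies in $\cC$ for
every $x$, and
\begin{equation}\label{E:abelian}
(\cH_c,\cP_c)(u(x))=\sum_{r=0}^dx_{c,r}^2\,(|l_{c,r}|,l_{c,r}).
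\end{equation}

\begin{proof}[Proof of Theorem \ref{T:smooth}]
Suppose that $f_r\approx0$ for $r<m$. By Lemmas
\ref{L:leading}--\ref{L:rigid}, $f_m\approx\Psi(h,P)$ for a polynomial
$\Psi$. We may take $\Psi$ homogeneous of degree $m/2$, and zero if $m$ is
odd. Then $I-\Psi(\cH,\cP)$ is again a first integral. By Proposition
\ref{P:slice}(ii), its Taylor terms of degree at most $m$ vanish on $\cN$.
By induction we obtain a formal series $\Phi$ such that, for every $m$, the
Taylor terms of $(I-\Phi_m(\cH,\cP))\circ\Theta$ of degree at most $2m+1$
vanish on $\cN$. By density they vanish on the whole cone $q=0$. The
asserted estimate now follows from Taylor's theorem, Proposition
\ref{P:slice}(i), and gauge invariance.

Let $I$ be analytic. The Taylor series of $I(u(x))$ at $x=0$ converges, and
it is obtained by substituting \eqref{E:abelian} in $\Phi$. Since
\eqref{E:abelian} is an invertible linear function of the squares
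$x_{c,r}^2$, the series $\Phi$ converges. For small $(e,z)$ with $q(z)=0$,
the value of $I-\Phi(\cH,\cP)$ at $\Theta(a,\varepsilon e,\varepsilon z)$
is an analytic function of $\varepsilon\in[0,1]$ with zero Taylor series at
$0$. Hence it vanishes. Proposition \ref{P:slice}(i) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\Phi$ be the convergent series given by Theorem \ref{T:smooth}. Let
$\mathcal O$ be the set of $y\in\R^{n(d+1)}$ such that $\Phi$ continues
analytically along the segment $[0,y]$. Then $\mathcal O$ is open, and
$\Phi$ extends to an analytic function on it. We claim that
\begin{equation}\label{E:domain}
(y_1,\dots,y_n)\in\mathcal O\quad\text{if each $y_c\in\R^{1+d}$ is zero or
in the open cone $\cH_c>|\cP_c|$.}
\end{equation}
The function $I(u(x))$ is analytic on all of $\R^{n(d+1)}$, and by its
Taylor series it is even in each variable. Hence it is an analytic function
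of the squares $x_{c,r}^2$ on a neighborhood of the closed positive
orthant. Thus $\mathcal O$ contains all the values \eqref{E:abelian}. The
directions of lattice vectors are dense in the sphere. By Carath\'eodory's
theorem, every point of the open cone is therefore a non-negative
combination of some basis of the form $(|l_r|,l_r)$. This proves
\eqref{E:domain}.

Put $Q=I-\Phi(\cH,\cP)$. By \eqref{E:domain}, $Q$ is analytic near every
point $(A,0)$. Let $Q_m(A;E)$ be the term of degree $m$ in its Taylor
expansion in $E$. We show that
\begin{equation}\label{E:Qm}
Q_m(A;E)=0\qquad\text{for all }(A,E)\in\cC .
\end{equation}
By Theorem \ref{T:smooth}, this is true when $A$ is near a fixed $a\in U$.
By Proposition \ref{P:dense}, it suffices to treat irreducible $A$. Put
$A_t=a+t(A-a)$. The Fredholm operators $\Delta_{A_t}$ depend polynomially
on $t$, and $\Delta_{A_1}$ is invertible. By the analytic Fredholm theorem,
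\[
E_t=E-d_{A_t}\Delta_{A_t}^{-1}\dv_{A_t}E
\]
is meromorphic in $t\in\C$. It satisfies $\dv_{A_t}E_t=0$, and it equals
$E$ at $t=1$. The function $Q_m(A_t;E_t)$ is meromorphic near $[0,1]$ and
vanishes for small real $t\neq0$. Hence it vanishes at $t=1$, which proves
\eqref{E:Qm}.

Now fix any $A$. Let $Z=\ker\dv_A$, and let $Z'$ be the open set of
$E\in Z$ with $(\cH,\cP)(A,E)\in\mathcal O$. By \eqref{E:dominant},
$\cH_c>|\cP_c|$ unless $E_c$ lies in a fixed space of dimension at most
$d$. The $\fg_c$-component of $Z$ is infinite dimensional since $d\geq2$.
Thus $Z'$ contains the complement of finitely many closed subspaces of
infinite codimension, and hence it is connected. The function
$Q(A,\cdot)$ is analytic on $Z'$, and by \eqref{E:Qm} it vanishes near
$0\in Z'$. Consequently $I=\Phi(\cH,\cP)$ at every point of $\cC$ at which
$(\cH,\cP)\in\mathcal O$.

At a remaining point of $\cC$ we have $\cH_c=|\cP_c|>0$ for some values of
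$c$. For these $c$, equation \eqref{E:dominant} shows that the electric and
the magnetic energy are both $\cH_c/2$. Replace the corresponding $E_c$ by
$tE_c$, $0<t<1$. This preserves the constraint and changes $(\cH_c,\cP_c)$
into $(\frac12(1+t^2)\cH_c,t\cP_c)$, which lies in the open cone. As
$t\to1$, the value of $I$ is obtained as a limit of $\Phi$ along a path
that depends only on $(\cH,\cP)$. Taking this limit as the definition of
$\Phi$ at such points completes the proof.
\end{proof}

\begin{corollary}\label{C:time}
Let $I_0,\dots,I_N$ be real analytic near $\cC$ and gauge invariant on
$\cC$. Suppose that the time derivative of $\sum_rt^rI_r$ by virtue of
\eqref{E:YM} vanishes for all $t$ and all smooth data in $\cC$. Then
$I_r=0$ on $\cC$ for $r\geq1$, and $I_0$ is a function of $\cH,\cP$ on
$\cC$.
\end{corollary}

\begin{proof}
Let $N\geq1$. Then $I_N$ is a first integral, and $\dot I_{N-1}=-NI_N$
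along smooth solutions. The solution with initial value $u(x)$ is a finite
sum of $\ft$-valued plane waves, so it stays in a compact subset of $\cC$.
Hence $I_{N-1}$ is bounded along it, and $I_N(u(x))=0$ for all $x$. By
\eqref{E:abelian}, the series $\Phi$ of $I_N$ is zero. The proof of Theorem
\ref{T:main} then shows that $I_N=0$ on $\cC$. Now use induction on $N$.
\end{proof}

\appendix
\section{}

Here we prove Propositions \ref{P:slice} and \ref{P:dense}.

\begin{proof}[Proof of Proposition \ref{P:slice}]
For a pair $(A,E)$ with $a=\pi A\in U$ put
\[
B=A-a,\qquad e=\pi E,\qquad\Pi=\pr_aE,
\]
and write $E=e+\Pi+d_a\phi$ with $\pi\phi=0$. The pairs with $\dv_aB=0$
form an analytic submanifold $\mathcal S$ with coordinates
$(a,e,B,\Pi,\phi)$. On $\mathcal S$ the Gauss expression is
\[
\dv_AE=\Delta_a\phi+[B_\mu,\,e_\mu+\Pi_\mu+(d_a\phi)_\mu].
\]
The operator $\Delta_a$ is invertible on $\ker\pi$. Hence for small $B$ the
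linear equation $(1-\pi)\dv_AE=0$ has a unique solution $\phi$, which is
analytic in $(a,e,B,\Pi)$ and is $O(2)$. This defines $\Theta$.

For $\tau\in\ft$ the form $[\tau,B]$ is transverse, so it is orthogonal to
$e$ and to $d_a\phi$. Also,
\begin{equation}\label{E:modulus}
|z_j|^2=\frac{\omega_j^2|B_j|^2+|\Pi_j|^2}{2\omega_j}
-\operatorname{Re}(\ii B_j\cdot\bar\Pi_j),
\end{equation}
where the first term is even and the second is odd under $j\mapsto-j$.
Therefore
\[
\int\langle\tau,\dv_AE\rangle=\int[\tau,B]\cdot\Pi
=\sum_j\ii\alpha_j(\tau)B_j\cdot\bar\Pi_j=-q(\tau).
\]
This proves the first assertion of (i). For the second, let $A^\chi$ be the
transform of $A$ by $\exp\chi$, where $\chi\in H^{s+1}\cap\ker\pi$. The
analytic map $(A,\chi)\mapsto\dv_{\pi A^\chi}A^\chi$ takes values in
$H^{s-1}\cap\ker\pi$. Its derivative in $\chi$ at $(a_0,0)$ is the
isomorphism $\Delta_{a_0}$. The implicit function theorem now gives (i).

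For any $B$ with $\pi B=0$, transverse or not,
$\cV(a+B)=\cV_2+\cV_3+O(4)$, where
\begin{equation}\label{E:V2}
\cV_2=\tfrac12\sum_j\bigl(|p_j|^2|B_j|^2-|p_j\cdot B_j|^2\bigr).
\end{equation}
Together with \eqref{E:modulus} this gives the formula for $\cH_c$ in (ii).
Since $F_{\mu\nu}=\partial_\mu A_\nu-D_\nu A_\mu$, on $\cC\cap\mathcal S$
we have
\[
\cP_{c,\mu}=-\int E_c\cdot\partial_\mu A_c
=-\int\Pi_c\cdot\partial_\mu B_c=P_{c,\mu},
\]
again by \eqref{E:modulus}.

We turn to (iii). If $z\in V(a)$, then $B$ and $\Pi$ are trigonometric
polynomials, and $\phi$ is smooth by elliptic regularity. The construction
can be carried out with any larger value of $s$. Hence all quantities below,
evaluated at $(a,\varepsilon e,\varepsilon z)$, are analytic near
$\varepsilon=0$ with values in any prescribed Sobolev space. Consider
\[
\dot A=E+d_A\chi,\qquad\dot E=-\delta\cV/\delta A+[E,\chi],\qquad
\pi\chi=0 .
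\]
Then $\dot a=e+\pi[B,\chi]$. The vector is tangent to $\mathcal S$ when
$\dv_a\dot B+[\dot a_\mu,B_\mu]=0$, that is, when
\[
\Delta_a(\phi+\chi)+\dv_a[B,\chi]
+\bigl[e_\mu+\pi[B_\mu,\chi],B_\mu\bigr]=0 .
\]
Every term of this equation lies in $\ker\pi$. For small $B$ it has a unique
solution $\chi$, which is smooth and $O(2)$. At a point of $\cC$ both
\eqref{E:YM} and the gauge vector annihilate the differential of $\dv_AE$.
Hence $(\dot A,\dot E)$ is tangent to the image of $\Theta$, and it equals
$d\Theta(X)$ with $Xq=0$.

It remains to compute $X$. We have $\dot a=e+O(3)$ and
\[
\nabla_tB=\pr_a\dot A=\Pi+O(3).
\]
Differentiating $\Pi=\pr_aE$ gives
$\nabla_t\Pi=\pr_a\dot E+\pr_a(\partial_t\pr_a)E$. The operator
$\pr_a(\partial_t\pr_a)$ annihilates $e$ and $\Pi$, and on $d_a\phi$ it
gives $O(3)$. Therefore
\[
\nabla_t\Pi_j=-\omega_j^2B_j-\partial\cV_3/\partial B_{-j}+O(3).
\]
Substituting these in
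$z_j=(\omega_j^{1/2}B_j+\ii\omega_j^{-1/2}\Pi_j)/\sqrt2$, and using
\[
\bar z_{-j}=\frac{\omega_j^{1/2}B_j-\ii\omega_j^{-1/2}\Pi_j}{\sqrt2},\qquad
\frac{\partial\cV_3}{\partial\bar z_j}
=\frac1{\sqrt{2\omega_j}}\frac{\partial\cV_3}{\partial B_{-j}},
\]
we obtain the formula for $\nabla_tz_j$.

Finally, $\pi(\delta\cV/\delta A)$ is the gradient of $\cV(a+B)$ in $a$
with the form $B$ held fixed. The last term in \eqref{E:V2} has zero
gradient when $B$ is transverse. Hence
\[
\dot e=-\sum_j\omega_j|B_j|^2\operatorname{grad}\omega_j+O(3).
\]
Since $\omega_j|B_j|^2=\frac12|z_j+\bar z_{-j}|^2$, this is the formula
in (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:dense}]
Let $(A,E)\in\cC$, and suppose that the finite dimensional space
$\fk=\ker d_A$ is non-zero. We first find a smooth one-form $C$ such that,
for all non-zero $\eta\in\fk$,
\begin{equation}\label{E:C}
\int E\cdot[C,\eta]=0,\qquad[C,\eta]\notin\operatorname{im}d_A .
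\end{equation}
Choose a basis $\{y_b\}$, $b=1,\dots,\dim\fg$, of $\fg$, a non-zero
$k\in\Lambda$, a unit vector $w\perp k$, and an integer $N>\dim\fk$. For a
unit vector $\gamma\in\R^N$ and a positive integer $\lambda$ put
\[
C=\sum_b\sum_{r=1}^N\gamma_r\cos\bigl(\lambda(bN+r)k\cdot x\bigr)\,
w\otimes y_b .
\]
Suppose that $[C,\eta]=d_A\phi$, where $\eta\in\fk$, $\|\eta\|_{L^2}=1$ and
$\phi\perp\fk$. Then $\phi$ is bounded in $L^2$ independently of
$\lambda,\gamma,\eta$, and so is
\[
[D_\mu C_\nu-D_\nu C_\mu,\eta]=[F_{\mu\nu},\phi].
\]
By the Riemann-Lebesgue lemma, however, the squared $L^2$-norm of the
left-hand side, summed over $\mu,\nu$ and divided by $\lambda^2$, tends to
\[
|k|^2\sum_{b,r}\gamma_r^2(bN+r)^2\,\|[y_b,\eta]\|_{L^2}^2
\]
as $\lambda\to\infty$, uniformly in the unit vectors $\gamma$ and $\eta$.
The limit is positive because $\fg$ has trivial center. Thus for large
$\lambda$ the second condition in \eqref{E:C} holds for every $\gamma$. The
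first condition consists of $\dim\fk$ linear equations for $\gamma$, so it
can be satisfied as well.

Let $\pi_{\fk}$ be the $L^2$-projection onto $\fk$, and define
$L_\varepsilon:H^{s-1}\to H^{s-2}$ by
\[
L_\varepsilon E'=(1-\pi_{\fk})\dv_{A+\varepsilon C}E'
+\pi_{\fk}[C_\mu,E'_\mu].
\]
By the first condition in \eqref{E:C}, $L_0E=0$. The operator $\dv_A$ maps
onto $\fk^\perp$. The map $E'\mapsto\pi_{\fk}[C_\mu,E'_\mu]$ takes
$\ker\dv_A$ onto $\fk$, since otherwise some $[C,\eta]$, $\eta\neq0$, would
be orthogonal to $\ker\dv_A$ and would lie in $\operatorname{im}d_A$. Thus
$L_0$ is onto. Hence for small $\varepsilon$ the operator $L_\varepsilon$
is onto, and its kernel contains an element $E_\varepsilon$ tending to $E$.
Finally,
\[
\pi_{\fk}\dv_{A+\varepsilon C}E'=\varepsilon\,\pi_{\fk}[C_\mu,E'_\mu].
\]
So for small $\varepsilon\neq0$ the operator $\dv_{A+\varepsilon C}$ is
onto and has the same kernel as $L_\varepsilon$. The pairs
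$(A+\varepsilon C,E_\varepsilon)$ give the required approximation.
\end{proof}

\end{document}
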